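\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{thrmx}{Theorem}
\renewcommand{\thethrmx}{\Alph{thrmx}}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmple}[thrm]{Example}
\newtheorem{rmk}[thrm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pl}{Pl}
\DeclareMathOperator{\rk}{rk}

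\title[Khovanskii--Teissier inequalities for perverse sheaves]
{Khovanskii--Teissier inequalities for simple perverse sheaves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the polar degrees $\delta_0,\dots,\delta_n$ of a geometrically simple $\ell$-adic perverse sheaf on a projective space over a finite field form a log-concave sequence. No restriction is placed on the singularities or on the wild ramification. In particular
\[
\delta_j\leq \frac{\delta_1^{\,j}}{\delta_0^{\,j-1}},
\]
so the Betti numbers and the complexity of the sheaf are bounded, explicitly and with optimal order, by two numbers read off from a general curve section. As a special case, the inequalities of Chern classes of Lu--Xiao have an analogue for the intersection cohomology of an arbitrary embedded projective variety in any characteristic. The proof combines crystalline companions with a $p$-adic zero estimate of Shidlovsky type, obtained by Frobenius descent.
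\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unless stated otherwise, varieties are defined over $\overline{\mathbb F}_p$ and sheaves have coefficients in $\overline{\mathbb Q}_\ell$, with $\ell\neq p$. Tate twists are ignored. A simple perverse sheaf is \emph{arithmetic} if it descends to a finite field. By \cite[\S1.3]{De}, this is the same as asking that its isomorphism class be fixed by a power of Frobenius.

Let $P$ be a perverse sheaf on $\PP^N$ whose support has dimension $n$. For $0\leq j\leq n$, let $\Lambda_j$ be a general linear subspace of codimension $n-j$, and put
\[
P_j=P|_{\Lambda_j}[j-n],\qquad \chi_j=\chi(\Lambda_j,P_j).
\]
Each $P_j$ is perverse. With $\chi_j=0$ for $j<0$, the \emph{polar degrees} of $P$ are
\[
\delta_j=\delta_j(P)=\chi_j+2\chi_{j-1}+\chi_{j-2},\qquad 0\leq j\leq n.
\]
They are nonnegative integers. They are the multidegrees of the characteristic cycle of \cite{SaCC}, but we only use the definition above.

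\subsection{Motivation}
Let $X$ be a complex projective manifold of dimension $n$ with an ample line bundle $L$. Koll\'ar and Matsusaka \cite{KM} proved that $L^n$ and $K_X\cdot L^{n-1}$ control the Hilbert polynomial. Lu and Xiao \cite{LX} proved that they control all Chern numbers, in the form
\[
|c_\lambda(X)\cdot L^{n-j}|\leq \frac{Q_\lambda(L^n,K_X\cdot L^{n-1})}{(L^n)^{j-1}},\qquad |\lambda|=j,\quad \deg Q_\lambda\leq j,
\]
and so recovered the boundedness of Chern ratios of Du and Sun \cite{DS}.

When $L$ is very ample, the mechanism is easy to describe. The polar degrees of the constant perverse sheaf on $X$ are the numbers $c_j(J^1L)\cdot L^{n-j}$, where $J^1L$ is the jet bundle. They are the multidegrees of the conormal variety of $X$. This variety is irreducible, so the Khovanskii--Teissier inequalities apply, and they bound everything by $\delta_0=L^n$ and $\delta_1=(K_X+(n+1)L)\cdot L^{n-1}$. See Zak \cite{Zak} for such bounds, and Huh \cite{Huh} for the related log-concavity of Milnor numbers.

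For a singular variety, or for a ramified local system, the conormal variety is replaced by the characteristic cycle. This cycle is usually reducible even when the sheaf is simple, and in characteristic $p$ it need not be Lagrangian. The Khovanskii--Teissier inequalities say nothing about it. One may nevertheless ask:
\begin{quote}
\emph{Does a simple perverse sheaf satisfy the inequalities of an irreducible variety? In particular, is its cohomology controlled by $\delta_0$ and $\delta_1$?}
\end{quote}

In characteristic $p$ this belongs to the problem of bounding Betti numbers by rank and ramification, which governs the constants in estimates for exponential sums; see \cite{Ka01,WZ}. Hu and Teyssier \cite{HT} bound the Betti numbers of a local system on a fixed variety by its rank times a polynomial in its \emph{largest} logarithmic conductor. In quantitative sheaf theory \cite{SFFK}, the six operations are controlled by a complexity which is defined through the Betti numbers of linear sections of \emph{all} dimensions. We show that for simple arithmetic sheaves the sections of dimension at most one suffice.

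\subsection{Main results}

\begin{thrmx}\label{A}
Let $P$ be an arithmetic simple perverse sheaf on $\PP^N$ whose support has dimension $n$. Then the sequence $\delta_0,\dots,\delta_n$ has no internal zeros and
\[
\delta_j^2\geq\delta_{j-1}\delta_{j+1}\qquad(0<j<n).
\]
In particular $\delta_j\leq\delta_1^{\,j}/\delta_0^{\,j-1}$ for all $j$, and
\[
\sum_i\dim H^i(\PP^N,P)\leq\sum_{j=0}^n(n-j+1)\frac{\delta_1^{\,j}}{\delta_0^{\,j-1}}.
\]
\end{thrmx}

The constant sheaf on a smooth hypersurface of degree $d$ has $\delta_j=d(d-1)^j$, so the inequalities between polar degrees are sharp. Simplicity is needed, because adding copies of the constant sheaf on a linear $\PP^n$ increases $\delta_0$ and no other polar degree.

Theorem \ref{A} follows from the next two estimates. We write $\IC(\cF)$ for the perverse intermediate extension of a lisse sheaf $\cF$.

\begin{thrmx}\label{B}
\leavevmode
\begin{enumerate}
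\item Let $\cF$ be an irreducible lisse sheaf of rank $r$ on a dense open subset of $\PP^n$, with $\IC(\cF)$ arithmetic. Let $a$ be the sum of the local Artin conductors of $\cF$ on a general line. Then $\IC(\cF)$ has $\delta_0=r$, $\delta_1=a$ and
\[
\delta_n\leq\frac{a^n}{r^{n-1}}.
\]
\item Let $P$ be as in Theorem \ref{A}. If $\delta_j>0$ and $1\leq m\leq n-j$, then
\[
\sum_{i=0}^m\binom mi\delta_{j+i}\leq\frac{(\delta_j+\delta_{j+1})^m}{\delta_j^{\,m-1}}.
\]
\end{enumerate}
\end{thrmx}

Part (1) is the main point. Its proof follows the pattern of the Siegel--Shidlovsky method \cite{Sh}. We replace $\cF$ by an overconvergent $F$-isocrystal. Differentiating $\delta_n$ suitable sections at most $b$ times gives a space of dimension $\delta_n\binom{b+n}{n}$, and hence a section vanishing to order about $b(\delta_n/r)^{1/n}$ at a point. Its Wronskian vanishes to $r$ times this order, but behaves like a polynomial of degree $ab$.

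For this comparison one needs a lower bound for the size of the Wronskian. There is no formal reason for one, because an irreducible overconvergent isocrystal usually becomes reducible after $p$-adic completion. We obtain the bound by descending almost horizontal subspaces along Frobenius, using Dwork's left inverse of Frobenius. Part (2) is deduced from part (1) by a twisted Radon transform and a covering argument.

\begin{rmk}
The passage to isocrystals uses Kedlaya's theorem on crystalline companions, which we cite from the preprint \cite{Ke26}. It is the reason for the arithmeticity assumption, and we make no claim for non-arithmetic sheaves.
\end{rmk}

\subsection{Applications and extensions}

\subsubsection{Singular varieties}
The first application holds over every field.

\begin{cor}\label{IH}
Let $X\subset\PP^N$ be an integral projective variety of dimension $n\geq1$ and degree $d$ over any algebraically closed field. Let $g$ be the geometric genus of a general curve section. Then the polar degrees of the intersection complex of $X$ are log-concave, and
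\[
\sum_i\dim\IH^i(X)\leq\sum_{j=0}^n(n-j+1)\frac{(2g-2+2d)^j}{d^{\,j-1}}.
\]
\end{cor}

If $X$ is normal and $L=\cO_X(1)$, then $2g-2+2d=(K_X+(n+1)L)\cdot L^{n-1}$, and the bound has the same shape as in \cite{LX}. It gives a singular counterpart of the theorem of Du and Sun.

\begin{cor}\label{klt}
Let $X$ be a complex projective klt variety of dimension $n$ such that $sK_X$ is Cartier for some $s\geq1$, and $K_X$ or $-K_X$ is ample. Then $\sum_i\dim\IH^i(X)\leq c(n,s)\,|K_X^n|$, where $c(n,s)$ depends only on $n$ and $s$.
\end{cor}

\subsubsection{Complexity and exponential sums}

\begin{cor}\label{complexity}
In Theorem \ref{A}, the complexity of $P$ in the sense of \cite{SFFK} satisfies
\[
c(P)\leq\binom{n+2}{2}\max\Big\{\delta_0,\frac{\delta_1^n}{\delta_0^{\,n-1}}\Big\}.
\]
In Theorem \ref{B}(1), the Fourier transform of $\IC(\cF)$ on a general affine chart has generic rank at most $a^n/r^{n-1}$.
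\end{cor}

For example, suppose that $\cF$ is lisse off a hypersurface of degree $d$, along which its local monodromies are tame pseudo-reflections. Then $a=d$, and our bound is $d^n/r^{n-1}$. A bound using only the rank, the degree of the hypersurface and the largest slope cannot have order below $rd^n$.

\medskip
Section \ref{prel} collects the $\ell$-adic and $p$-adic tools. Theorems \ref{B} and \ref{A} are proved in Section \ref{main}, and the corollaries in Section \ref{appl}.

\section{Preliminaries}\label{prel}

\subsection{Polar degrees}
We use \cite{BBD} for perverse sheaves and \cite{KL} for the Fourier transform. Simple perverse sheaves remain simple under partial Fourier transforms. Up to shift, they also remain simple under pullback by smooth surjections with connected fibres. Intermediate extension commutes with restriction to a general fibre, and to a general linear subspace. We write $\cL_\psi$ for a nontrivial Artin--Schreier sheaf, and $\cL_\mu$ for a Kummer sheaf extended by zero to $\A^1$.

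\begin{lem}\label{fourier}
Let $P$ be perverse, let $\A\subset\Lambda_j$ be the complement of a general hyperplane, and let $\xi$ be a general linear function on $\A$. Then
\[
\delta_j=\chi_c(\A,P_j\otimes\cL_\psi(\xi)).
\]
Thus $\delta_j$ is the generic rank of the Fourier transform of $P_j|_\A$, and $\delta_j\geq0$.
\end{lem}

\begin{proof}
We may assume $\dim\A>0$. The hyperplane at infinity is a general member of the pencil defined by $\xi$, so $R\xi_!P_j$ is unramified at $\infty$. By the Grothendieck--Ogg--Shafarevich formula, twisting it by $\cL_\psi$ subtracts the Euler characteristic $-(\chi_{j-1}+\chi_{j-2})$ of a general stalk from $\chi_c(\A,P_j)=\chi_j+\chi_{j-1}$.
\end{proof}

\begin{lem}\label{betti}
For any perverse $P$ we have $\sum_i\dim H^i(P)\leq\sum_j(n-j+1)\delta_j$.
\end{lem}

\begin{proof}
Put $\beta_j=h^0(P_j)$ and $\alpha_j=h^{-1}(P_{j+1})+h^1(P_{j+1})$, both zero for $j<0$. The weak Lefschetz theorem and its dual give $h^{\pm i}(P_j)=h^{\pm1}(P_{j-i+1})\leq\beta_{j-i}$ for $i\geq1$. Hence $\alpha_j\leq2\beta_j$ and $\chi_j+\chi_{j-1}=\beta_j+\beta_{j-1}-\alpha_{j-1}$. It follows that $\delta_j\geq\beta_j-\beta_{j-2}$. Therefore $h^i(P)\leq\beta_{n-|i|}\leq\delta_{n-|i|}+\delta_{n-|i|-2}+\cdots$, and we sum over $i$.
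\end{proof}

The next statement combines the Grothendieck--Ogg--Shafarevich formula with \cite[Corollary 3.9]{SaW}.

\begin{lem}\label{conductor}
Let $P$ be perverse on $\PP^n$ with full support. For a prime divisor $D$, let $a_D(P)$ be the Artin conductor of $P_1$ at a point of $D\cap\Lambda_1$. Then $\delta_1=\sum_Da_D(P)\deg D$, and $a_D(P)$ depends only on $P$ \'etale locally at the generic point of $D$.
\end{lem}

\subsection{Differential modules}
Let $K$ be a finite extension of $\mathbb Q_p$ with residue field $\mathbb F_q$, containing an element $\pi$ with $\pi^{p-1}=-p$. Recall that $|\alpha!/\pi^{|\alpha|}|$ is at least $1$ and grows at most polynomially in $|\alpha|$. Frobenius structures will be $K$-linear and relative to the $q$-th power map. We enlarge $K$ and $q$ when convenient.

Let $\cR$ be the Robba ring in a variable $z$ over a complete extension of $K$, and let $\cR^+$ be the subring of series without negative powers. A differential module $V$ over $\cR$ with Frobenius structure has a slope decomposition $V=\bigoplus_{\beta\geq0}V_\beta$; see \cite{CM} or \cite[\S12.6]{Ke10}. For all small $\tau>0$, after extension to the completed function field at radius $|z|=e^{-\tau}$,
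\begin{equation}\label{slope}
|\partial_z/\pi|_{\rm sp}=e^{(1+\beta)\tau}\quad\text{on every nonzero subquotient of }V_\beta.
\end{equation}
Here $|\cdot|_{\rm sp}$ is the spectral radius. The irregularity is $\Irr V=\sum\beta\rk V_\beta$.

\begin{lem}\label{family}
Let $B$ be the dagger algebra of a smooth connected affine variety, and let $V$ be a free module with Frobenius structure and integrable connection over the relative Robba ring $\cR_B$. After a base change of $B$ which is dominant and generically finite on special fibres, the following holds. The sections killed by $\partial_z$ form a free $B$-module, which specializes to the space of horizontal sections on every fibre, and all fibres have the same irregularity. Here we take fibres at points with values in finite extensions of $K$, and at the Gauss point of $B$.
\end{lem}

\begin{proof}
This is a consequence of Kedlaya's relative local monodromy theorem \cite[\S5.1]{Ke06}; see also \cite{La}. After such a base change, $V$ becomes unipotent on a finite \'etale extension of $\cR_B$ which is again a relative Robba ring, in a variable $z'$. There the relative connection is $d+\nu\,dz'/z'$ with $\nu$ a nilpotent matrix over $B$. The horizontal sections of $V$ are the summand of $\ker\nu$ cut out by the trace. This description commutes with specialization after shrinking the base. The irregularity of a fibre is the Swan conductor of its local monodromy \cite{Ts}. It is constant after shrinking, because the ramification filtration in a family of covers is constant on a dense open set.
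\end{proof}

\subsection{Companions and arithmetic \texorpdfstring{$\mathcal D$}{D}-modules}

\begin{thrm}[Kedlaya \cite{Ke26}]\label{companion}
Let $\cF$ be an irreducible lisse sheaf with determinant of finite order on a smooth variety over a finite field. There is an overconvergent $F$-isocrystal $\cE$, called a companion of $\cF$, with the same characteristic polynomials of Frobenius at all closed points. Both objects are pure of weight zero.
\end{thrm}

If $\cF$ is geometrically irreducible, then $\cE$ is irreducible even without its Frobenius structure. Indeed, it is semisimple by purity \cite[\S4]{AC}. The dimension of its algebra of horizontal endomorphisms is that of the top compactly supported cohomology of $\cE\otimes\cE^\vee$. By weights this dimension is determined by the $L$-function, so it equals $1$.

Suppose now that $\cF$ and $\cE$ live on the complement $\jmath:U\hookrightarrow\A^n$ of a hypersurface. Let $E$ be the module of sections of $\cE$ over the dagger algebra of $U$, with the connection written $\partial_1,\dots,\partial_n$. We use the following known facts about overholonomic arithmetic $\mathcal D$-modules with Frobenius structure on $\A^n$, overconvergent at infinity. We call them simply $\mathcal D$-modules.

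\begin{lem}\label{Dmod}
\leavevmode
\begin{enumerate}
\item \emph{(\cite{CT}, \cite[\S\S1, 4]{AC})} $\jmath_+\cE$ is a $\mathcal D$-module with global sections $E$. It contains the intermediate extension $\jmath_{!+}\cE$, whose formation commutes with duality. The stalks of $\jmath_{!+}\cE$ and $\IC(\cF)$ have the same traces for all powers of Frobenius. The trace formula holds for $\mathcal D$-modules.
\item \emph{(\cite{Hu98,NH}, \cite[\S4]{AC})} The global sections functor is exact. Extraordinary restriction to a hyperplane $\{l=0\}$ is computed by multiplication by $l$. The Fourier transform is an exact functor on $\mathcal D$-modules, and its fibres are computed by the Koszul complexes of the operators $\partial_i+\pi\xi_i$ on global sections. In particular, for general $\xi$ such a complex has homology only in degree zero.
\item \emph{(\cite{CM,Cr,AM})} Let $n=1$. For $x\in\A^1\setminus U$, let $S_x$ be the space of horizontal sections of $E^\vee$ over the Robba ring $\cR_x$ at $x$. If $v$ is a section of $\jmath_{!+}\cE$ and $s\in S_x$, then $\langle s,v\rangle\in\cR_x^+$. If $\cE$ is nonsingular at $\infty$, then the Euler characteristic of $\jmath_{!+}\cE$ on $\A^1$, with the perverse sign convention, is
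\[
-\rk\cE+\sum_x(\rk\cE+\Irr_x\cE-\dim S_x).
\]
\end{enumerate}
\end{lem}

\section{Proof of the main results}\label{main}

\subsection{The setting}
We begin with Theorem \ref{B}(1). The equalities $\delta_0=r$ and $\delta_1=a$ follow from the definition and Lemma \ref{conductor}. We may assume $n\geq2$ and $\delta:=\delta_n>0$.

Descend $\cF$ to a finite field, twist it so that its determinant has finite order \cite[\S1.3]{De}, and take a companion $\cE$. Choose a general hyperplane $H$, with complement $\A^n$. Then $\cE$ is defined at the generic point of $H$. Restrict $\cE$ to $U=\{f\neq0\}\subset\A^n$, where $f=\prod f_D$ is a product of distinct absolutely irreducible polynomials. Shrinking $U$, we may assume that $x_1,\dots,x_n$ are among them and that $E$ is free. We fix a basis of $E$, and lift each $f_D$ to $\cO_K[x]$ by Teichm\"uller coefficients. Let
\[
M\subset E
\]
be the module of global sections of $\jmath_{!+}\cE$.

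For $t\geq0$ consider the affinoid
\[
U_t=\{|x_1|,\dots,|x_n|\leq e^t,\ |f|\geq e^{-t}\}.
\]
Let $\|\cdot\|_t$ be the supremum norm on $U_t$, extended to sections by means of the fixed basis. Every element of $E$ is defined on $U_t$ for some $t>0$, and $\|\cdot\|_0$ is the Gauss norm. We have the three circles property:
\begin{equation}\label{convex}
t\longmapsto\log\|v\|_t\quad\text{is convex.}
\end{equation}
To see this, view $U_t$ as the hypersurface $yf=1$ in a polydisc of radius $e^t$. The standard monomials for a graded monomial order are orthogonal for all the quotient norms, so these norms are log-convex in $t$. Passing to spectral norms preserves this. Also, overconvergence of the connection means that for $v\in E$ and $\epsilon>0$ there is $t>0$ with
\begin{equation}\label{overconv}
\|(\partial/\pi)^\alpha v\|_t=O(e^{\epsilon|\alpha|}).
\end{equation}

Take a general Teichm\"uller point $\xi\in\cO_K^n$. By Lemma \ref{Dmod}(2), applied to $\jmath_+\cE/\jmath_{!+}\cE$, the map
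\[
M\Big/\sum_i(\partial_i+\pi\xi_i)M\longrightarrow E\Big/\sum_i(\partial_i+\pi\xi_i)E
\]
is injective. By the same lemma applied to $\jmath_{!+}\cE$, the dimension of the source is an Euler characteristic. By Lemmas \ref{Dmod}(1) and \ref{fourier} it equals $\delta$. We can therefore choose $v_1,\dots,v_\delta\in M$ and linear forms $\lambda_1,\dots,\lambda_\delta$ on $E$, vanishing on $\sum(\partial_i+\pi\xi_i)E$, such that $(\lambda_i(v_j))$ is the identity matrix.

The target above is finite-dimensional \cite{Ke06}. It follows that the $\lambda_i$ are bounded for each norm $\|\cdot\|_t$ with $t>0$ small. Indeed, by Baire's theorem there is $t'>0$ such that every section on $U_t$ is a combination of fixed cohomology representatives plus the boundary of a form on $U_{t'}$. The open mapping theorem then bounds the coefficients of this combination.

Fix $t_0>0$ so small that the $v_j$ and the Frobenius structure are defined on $U_{t_0}$, the module $E$ is defined on $U_{qt_0}$, and $\phi^{-1}(U_{qt_0})=U_{t_0}$ for the Frobenius lift $\phi(x_i)=x_i^q$. For a nonzero section $w$ of an exterior power of $E$ on $U_{t_0}$, put
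\[
\gamma(w)=\log\frac{\|w\|_{t_0}}{\|w\|_0}.
\]
This number plays the role of a degree. Below, $C$ denotes constants that depend only on the data fixed so far.

\subsection{A large space of sections}
For $b\geq1$, call a section \emph{normalized of order $b$} if it has the form
\[
v=\sum_{j=1}^\delta p_j(\partial/\pi)v_j,\qquad p_j\in K[T_1,\dots,T_n],\quad\deg p_j\leq b,
\]
where the largest absolute value of a coefficient of the $p_j$ is $1$.

\begin{lem}\label{lower}
Uniformly for normalized sections $v$ of order $b$, as $b\to\infty$,
\[
\log\|v\|_{t_0}\leq Cb,\qquad\log\|v\|_0\geq-o(b).
\]
\end{lem}

\begin{proof}
The first bound holds because the $\partial_i$ are bounded on $U_{t_0}$. For the second, consider the power series
\[
\widehat\lambda_i(v)=\sum_\alpha\lambda_i(x^\alpha v)\frac{\pi^{|\alpha|}\eta^\alpha}{\alpha!}\in K[[\eta_1,\dots,\eta_n]].
\]
Since $\lambda_i$ kills the image of $\partial_k+\pi\xi_k$, we have $\widehat\lambda_i(\partial_kv/\pi)=-(\xi_k+\eta_k)\widehat\lambda_i(v)$. Hence
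\[
\widehat\lambda_i(v)=\sum_j\widehat\lambda_i(v_j)\,p_j(-\xi-\eta).
\]
Fix $0<t<t_0/2$, and use the Gauss norm of radius $e^{-2t}$ in $\eta$. The left side has norm at most $C_t\|v\|_t$. The matrix $(\widehat\lambda_i(v_j))$ is independent of $v$, and its determinant has constant term $1$. Some $p_j(-\xi-\eta)$ has norm at least $e^{-2tb}$. Cramer's rule now gives $\log\|v\|_t\geq-2tb-C'_t$. By \eqref{convex},
\[
(1-t/t_0)\log\|v\|_0\geq-2tb-C'_t-(t/t_0)Cb.
\]
Divide by $b$, let $b\to\infty$, and then let $t\to0$.
\end{proof}

\subsection{A lower bound for Wronskians}
Let $\cH$ be the completion of $K(x)$ for the Gauss norm, with valuation ring $\cO$, and put $\theta_j=x_j\partial_j$. Fix $0<s<r$ and let $G=\bigwedge^sE\otimes\cH$. Let $\Pl$ be the quadratic Pl\"ucker map on $G$, whose zeros are the decomposable vectors. For $0\neq w\in G$ put
\[
\epsilon(w)=\max\left\{\frac{|\Pl(w)|}{|w|^2},\ \max_j\frac{\dist(\theta_jw,\cH w)}{|w|}\right\}.
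\]
This bounded function measures how far $w$ is from defining a horizontal subspace. A change of norms changes it by a bounded factor.

\begin{lem}\label{descent}
Every nonzero section $w$ of $\bigwedge^sE$ on $U_{t_0}$ satisfies
\[
\epsilon(w)\geq(2+\gamma(w))^{-C}.
\]
\end{lem}

\begin{proof}
\emph{Step 1: bounded $\gamma$.} If $\epsilon(w)=0$, then $w$ defines a horizontal subspace of dimension $s$ over the fraction field of the dagger algebra. Its intersection with $E$ contradicts the irreducibility of $\cE$. Thus $\epsilon$ is positive on all nonzero overconvergent sections. Since $K$ is locally compact, a set of sections bounded on $U_{t_0}$ is relatively compact on $U_{t_0/2}$. Normalizing $\|w\|_0=1$, we see that $\epsilon$ has a positive lower bound on any set where $\gamma$ is bounded.

It therefore suffices to construct from any $w$ a nonzero section $w'$ with
\begin{equation}\label{step}
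\epsilon(w')\leq C\epsilon(w),\qquad\gamma(w')\leq(\gamma(w)+C)/q.
\end{equation}
After $O(\log(2+\gamma(w)))$ repetitions, $\gamma$ is bounded and the lemma follows.

\emph{Step 2: the Frobenius projectors.} Let $F$ be the $\phi$-semilinear Frobenius of $G$, so that $\theta_jF=qF\theta_j$. By \eqref{overconv}, the derivatives of a basis generate an $\cO$-lattice $G_0\subset G$, which is stable under the $\theta_j$. The lattice
\[
G_1=\cO\cdot F(G_0)=\bigoplus_{i\in\{0,\dots,q-1\}^n}x^iF(G_0)
\]
is stable too. Let $\Pi_i$ be the projectors of this decomposition, and put
\[
T_i=\prod_{j=1}^n\binom{\theta_j-i_j+q-1}{q-1}.
\]
We have $\theta_j(x^{i'}Fg)=x^{i'}F((i'_j+q\theta_j)g)$. For $0<k<q$ the polynomial $\binom{qX}{k}$ lies in $p\mathbb Z_p[X]$. So, by Vandermonde's identity, $\binom{h+qX}{q-1}\equiv\binom h{q-1}$ modulo $p\mathbb Z_p[X]$. For $0\leq h\leq2q-2$, the last number is $1$ if $h=q-1$ and is divisible by $p$ otherwise. Consequently $T_i$ preserves each summand of $G_1$ and is congruent to $\Pi_i$ modulo $p$. Thus
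\begin{equation}\label{proj}
T_i(G_1)\subset G_1,\qquad\Pi_i=\lim_{k\to\infty}T_i^{\,p^k}.
\end{equation}

\emph{Step 3: descent.} Multiply $w$ by a constant so that it is primitive in $G_1$. Choose $i$ such that $\Pi_iw=x^iF(w')$ is primitive. Then $w'$ is primitive in $G_0$.

The sections on $U_{t_0}$ are the topological direct sum of the spaces $x^iF(\text{sections on }U_{qt_0})$. Hence $w'$ is defined on $U_{qt_0}$ and $\|w'\|_{qt_0}\leq C\|w\|_{t_0}$. Moreover $\|w'\|_0$ and $\|w\|_0$ are bounded above and below. Applying \eqref{convex} on $[0,qt_0]$ gives the second inequality in \eqref{step}.

For the first, choose $\eta_0\in K^\times$ with $|\eta_0|\leq C\epsilon(w)$ such that $\cO w+\eta_0G_1$ is stable under all $\theta_j$. Put $\eta=\eta_0/((q-1)!)^n$. If $|\eta|\geq1$ there is nothing to prove, because $\epsilon$ is bounded. Otherwise let
\[
J=\cO w+\eta G_1=G_1\cap(\cH w+\eta G_1).
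\]
This module is closed and stable under the $\theta_j$. Since $((q-1)!)^nT_i\in\mathbb Z[\theta]$, we have $T_i(\cO w)\subset\cH w+\eta G_1$. By \eqref{proj}, $J$ is stable under $T_i$, and hence under $\Pi_i$. So $F(w')$ is congruent to a unit multiple of $w$ modulo $\eta G_1$, and $J=\cO F(w')+\eta G_1$.

The congruence gives $|\Pl(w')|\leq C\epsilon(w)$, since $\Pl$ commutes with $F$. The relation $qF(\theta_jw')=\theta_jF(w')\in J$ gives $\dist(\theta_jw',\cH w')\leq C|\eta/q|$. This proves \eqref{step}.
\end{proof}

\begin{lem}\label{wronskian}
For every nonzero section $v$ of $E$ on $U_{t_0}$ there are multi-indices $\alpha_1,\dots,\alpha_r$, with $|\alpha_i|<r$, such that $W=\det(\partial^{\alpha_1}v,\dots,\partial^{\alpha_r}v)$ satisfies
\[
\|W\|_0\geq(2+\gamma(v))^{-C}\|v\|_0^r.
\]
\end{lem}

\begin{proof}
Normalize $\|v\|_0=1$, write $\gamma=\gamma(v)$, and start with $\alpha_1=0$. Suppose that $s<r$, that $|\alpha_i|<i$ for $i\leq s$, and that
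\[
w=\partial^{\alpha_1}v\wedge\dots\wedge\partial^{\alpha_s}v
\]
has $\|w\|_0\geq(2+\gamma)^{-C}$. Then $\gamma(w)\leq C(1+\gamma)$ and $\Pl(w)=0$. By Lemma \ref{descent}, after enlarging $C$, some $\partial_jw$ has distance at least $(2+\gamma)^{-C}$ from $\cH w$. The factors of $w$ have bounded Gauss norm. So, by the Leibniz rule, some $\partial_j\partial^{\alpha_i}v$ has distance at least $(2+\gamma)^{-C}$ from their span, again with a larger $C$. Take this section as the next factor.
\end{proof}

\subsection{Growth along the boundary}
Let $D$ be a prime divisor of $\PP^n\setminus U$, and let $0<\tau\leq t_0$. We attach to them a point of $U_\tau$, that is, an absolute value $|\cdot|_{D,\tau}$. For $D=H$ it is the Gauss norm of polyradius $e^\tau$. For $D\neq H$, let $\varpi$ be a uniformizer of $K$, and take the monomial absolute value on the regular local ring $\cO_K[x]_{(\varpi,f_D)}$ with $|f_D|=e^{-\tau}$. Let $\Omega_D$ be the completion of $K(x)$ for $|\cdot|_{D,\tau}$.

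These points have a concrete description. Suppose that $D\neq H$, and choose general integral linear coordinates. Let $L_D$ be the unramified extension of the Gauss completion of $K(x_2,\dots,x_n)$ generated by a root $y$ of $f_D$, viewed as a polynomial in $x_1$. Put $z=x_1-y$. Then $\Omega_D$ is the completion of $L_D(z)$ at radius $e^{-\tau}$. For $H$ the same holds with $z=1/x_1$, over the Gauss completion of $K(x_2/x_1,\dots,x_n/x_1)$.

\begin{lem}\label{jensen}
Let $W\neq0$ be a function on $U_{t_0}$, and let $x_0\in U_0(K)$. Then
\[
\tau\ord_{x_0}W\leq\sum_D\deg D\,\big(\log|W|_{D,\tau}-\log\|W\|_0\big).
\]
\end{lem}

\begin{proof}
Normalize $\|W\|_0=1$. The reduction $\overline W$ is a nonzero regular function on $U$. Let $n_D\in\mathbb Z$ be its pole order along $D$. Its divisor of zeros in $U$ has degree $\sum n_D\deg D$, so
\[
\ord_{x_0}W\leq\ord_{\overline x_0}\overline W\leq\sum_Dn_D\deg D.
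\]
In the Laurent expansion of $W$ along $D$, the coefficient of $z^{-n_D}$ is a unit. Hence $\log|W|_{D,\tau}\geq n_D\tau$.
\end{proof}

\begin{lem}\label{growth}
There are $\tau\in(0,t_0]$ and numbers $c_{D,1},\dots,c_{D,r}\geq0$, with
\[
\sum_D\deg D\sum_ic_{D,i}=a,
\]
having the following property. For each $D$ there is a basis $s_1,\dots,s_r$ of $E^\vee$ over a complete extension of $\Omega_D$ such that, for all $i$ and $j$,
\[
\log|\langle s_i,(\partial/\pi)^\alpha v_j\rangle|_{D,\tau}\leq c_{D,i}\,\tau|\alpha|+o(|\alpha|).
\]
\end{lem}

\begin{proof}
\emph{Step 1: the hyperplane $H$.} Consider the open unit polydisc, in the coordinates $x$, around the tautological $\Omega_H$-point. It lies in $U_\tau$. It also lies in a residue polydisc of $\PP^n$ over the generic point of $H$, on which $\cE^\vee$ has a basis of horizontal sections $s_i$. The functions $\langle s_i,v_j\rangle$ converge on our polydisc, and their Taylor coefficients are $\langle s_i,\partial^\alpha v_j/\alpha!\rangle$. So we can take $c_{H,i}=0$, for any $\tau$. From now on $D\neq H$.

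\emph{Step 2: restriction to closed lines.} Let $\Lambda=\{l=0\}$ be any lift of a general hyperplane. Multiplication by $l$ is injective on $M\subset E$, so the shifted extraordinary restriction of $\jmath_{!+}\cE$ to $\Lambda$ is a $\mathcal D$-module. Its dual has the same traces as $\IC(\cF^\vee)|_\Lambda[-1]=\IC(\cF^\vee|_\Lambda)$, and therefore the same traces as its own subquotient $\jmath_{!+}(\cE^\vee|_\Lambda)$. Any further constituents would change the Euler characteristic of the stalk at a general point of a largest component of their support. So there are none, and the restriction is $\jmath_{!+}(\cE|_\Lambda)$.

By iteration the same holds for a general line. On such a line, Lemma \ref{Dmod} gives
\begin{equation}\label{closed}
\sum_x(r+\Irr_x-\dim S_x)=a,\qquad\langle S_x,M\rangle\subset\cR_x^+.
\end{equation}

\emph{Step 3: the generic line in a fixed direction.} Let $u\in\cO_K^n$ have general reduction, and choose coordinates with $\partial_u=\partial/\partial x_1$. The general line in direction $u$ meets $D$ transversally in $\deg D$ points. Let $V_{D,u}$ be the differential module obtained from $E$ over the Robba ring of $L_D$.

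Apply Lemma \ref{family} to $E^\vee$ along a dense open subset of $D$. Over a finite extension of $L_D$ we obtain a space $S_{D,u}$ of horizontal sections of $V_{D,u}^\vee$, and \eqref{closed} gives
\begin{equation}\label{generic}
\sum_D\deg D\,(r+\Irr V_{D,u}-\dim S_{D,u})=a,\qquad\langle S_{D,u},M\rangle\subset\cR^+.
\end{equation}
For the inclusion, note that the coefficients of negative powers in $\langle s,v\rangle$ belong to the base dagger algebra. They vanish at all points above a dense open subset of its special fibre, and so they are zero.

If $s\in S_{D,u}$, then \eqref{generic} and the maximum principle give, for small $\tau$ and every $0<t\leq\tau$,
\[
|\langle s,(\partial/\pi)^\alpha v_j\rangle|_{D,\tau}\leq|\langle s,(\partial/\pi)^\alpha v_j\rangle|_{D,t}\leq C_t\|(\partial/\pi)^\alpha v_j\|_t.
\]
By \eqref{overconv}, the required estimate holds for $s$ with exponent $0$.

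\emph{Step 4: a dominant direction.} Choose more than $r(n-1)\#\{D\}$ general directions, any $n$ of which form a basis of $\cO_K^n$. Fix $\tau$ small enough for \eqref{slope} and Step 3 to apply to all the resulting modules $V_{D,u}$. The field $\Omega_D$ does not depend on $u$.

Let $Z$ be a Jordan--H\"older constituent of $E\otimes\Omega_D$ for the full connection. The operators $\partial_u$ commute, so their spectral radius on $Z$ is an ultrametric seminorm in $u$. Its maximum on $\cO_K^n$ is attained on every basis. Thus at most $n-1$ of our directions fail to attain it. There are at most $r$ constituents for each $D$, so one of our directions $u$ attains the maximum for all $D$ and all $Z$. We fix this $u$.

Let $E\otimes\Omega_D=\bigoplus E_\beta$ be induced by the slope decomposition of $V_{D,u}$. For $\beta\neq\beta'$, the component $E_\beta\to E_{\beta'}$ of any $\partial_k$ is linear and commutes with $\partial_u$. It vanishes by \eqref{slope}. Hence every $\partial_k/\pi$ preserves $E_\beta$, and by the choice of $u$ its spectral radius there is at most $e^{(1+\beta)\tau}$. The required estimate therefore holds on $E_\beta^\vee$ with exponent $1+\beta$.

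Finally, a basis of $S_{D,u}$ is linearly independent in $E_0^\vee$, after extension of scalars. Complete it to a basis adapted to the decomposition. The sum of the exponents is $r+\Irr V_{D,u}-\dim S_{D,u}$, and \eqref{generic} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(1)]
We may assume that $K$ was chosen so that there is a point $x_0\in U_0(K)$. Given a large $b$, let $\nu$ be the largest integer with
\[
r\binom{\nu-1+n}{n}<\delta\binom{b+n}{n}.
\]
Then $\nu/b\to(\delta/r)^{1/n}$. By linear algebra there is a normalized section $v$ of order $b$ which vanishes to order at least $\nu$ at $x_0$. Lemma \ref{lower} shows that $v\neq0$ and $\gamma(v)=O(b)$.

Let $W$ be given by Lemma \ref{wronskian}. Then
\[
\ord_{x_0}W\geq r(\nu-r),\qquad\log\|W\|_0\geq-o(b).
\]
Computing the determinant in the bases of Lemma \ref{growth} gives
\[
\log|W|_{D,\tau}\leq\tau b\sum_ic_{D,i}+o(b).
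\]
By Lemma \ref{jensen}, $r(\nu-r)\leq ab+o(b)$. Letting $b\to\infty$, we obtain $r(\delta/r)^{1/n}\leq a$.
\end{proof}

\subsection{The remaining polar degrees}
The rest of the argument is $\ell$-adic. We first put Theorem \ref{B}(1) in families.

\begin{lem}\label{fibres}
Let $B$ be a smooth connected variety, and let $\cK$ be an arithmetic simple perverse sheaf with full support on $\PP^m\times B$. Then the geometric generic fibre of $\cK$, shifted to be perverse, satisfies $\delta_i\leq\delta_1^{\,i}/\delta_0^{\,i-1}$ for $1\leq i\leq m$.
\end{lem}

\begin{proof}
Pulling back by $\PP^i\times{\rm GL}_{m+1}\times B\to\PP^m\times B$, we reduce to $i=m$. Write $\cK=\IC(\cG)$, and let $\overline\eta$ be a geometric generic point of $B$. The monodromy group of $\cG_{\overline\eta}$ is normal in that of $\cG$. By Clifford's theorem, $\cG_{\overline\eta}$ is semisimple and ${\rm Aut}(\overline\eta/\eta)$ permutes its isotypic components transitively. Their intermediate extensions thus have equal polar degrees. The inequality is homogeneous, so it suffices to treat one component $\cG'$.

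This component spreads out over an \'etale $B$-scheme and descends to a finite field. By Katz's specialization theorem \cite[Theorem 8.18.2]{Ka90}, its geometric monodromy group on a general closed fibre is the same as on the generic fibre. So on that fibre it is $\cF^{\oplus s}$ with $\cF$ irreducible, and the class of $\cF$ is fixed by a power of Frobenius. By generic base change, the polar degrees of $\IC(\cG')$ are $s$ times those of $\IC(\cF)$. Now apply Theorem \ref{B}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2)]
After a linear embedding we may assume $N>n$. Put $h=N-n+j\geq1$.

\emph{Step 1: a simple Radon transform.} Let $S$ be the variety of linearly independent tuples $w=(w_0,\dots,w_h)$ in $\A^{N+1}$. Let $P'$ be the pullback of $P$ under
\[
S\times\A^h\to\PP^N,\qquad(w,z)\mapsto\Big[w_0+\sum z_iw_i\Big].
\]
This map is smooth and surjective with connected fibres. For a nontrivial Kummer character $\mu$ of finite order, define a complex $T$ on $S\times\A^1\times\A^h$ as the direct image with stalks
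\[
T(w,c,\xi)=R\Gamma_c\big(\A^h_z,\ P'(w,z)\otimes\cL_\mu(c+\xi\cdot z)\big).
\]
We claim that $T$ is simple perverse, up to shift, for a suitable $\mu$.

Let $\widehat P'$ be the Fourier transform of $P'$ in $z$. The Fourier transform of $\cL_{\mu^{-1}}$ is $\cL_\mu$. Hence, up to shift, $T$ is the Fourier transform in $\sigma$ of the extension by zero of
\[
\widehat P'(w,\sigma\xi)\otimes\cL_{\mu^{-1}}(\sigma)
\]
across $\sigma=0$. On $\sigma\neq0$ this complex is simple perverse up to shift. Only finitely many tame characters occur in the nearby cycles of $\widehat P'(w,\sigma\xi)$ along $\sigma=0$. So, for all but finitely many $\mu$, the extension by zero equals the direct image and is the intermediate extension. This proves the claim, and we fix such a $\mu$.

\emph{Step 2: a family of sheaves on $\PP^m$.} Let $B$ be the variety of pairs $(g,\lambda)$, where $g:\A^{m+1}\times\A^h\to\A^{N+1}$ is linear and injective, and $\lambda$ is a linear form on $\A^{m+1}\times\A^h$. Let $d$ be a multiple of the order of $\mu$ which is prime to $p$, and write $y^d=(y_0^d,\dots,y_m^d)$. On $(\A^{m+1}\setminus0)\times B$ consider the direct image with stalks
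\begin{equation}\label{Kd}
R\Gamma_c\big(\A^h_z,\ P([g(y^d,z)])\otimes\cL_\mu(\lambda(y^d,z))\big)[j+m-n].
\end{equation}
Up to shift it is a pullback of $T$. For each fixed $y$, the relevant map $B\to S\times\A^1\times\A^h$ is surjective and is the restriction of a surjective linear map to an open set. The total map is therefore smooth and surjective with connected fibres, and \eqref{Kd} is simple perverse up to shift.

Let $\mathbb G_m$ act with weight $1$ on $y$ and weight $d$ on $z$. Since $\mu^d=1$, the construction descends to $\PP^m\times B$. The result is arithmetic and simple perverse, up to shift. Let $\cK_d$ be its geometric generic fibre over $B$, a perverse sheaf on $\PP^m$.

\emph{Step 3: the invariants of $\cK_d$.} Let $(g,\lambda)$ be generic. Let $Q$ be the complex \eqref{Kd} with $d$ replaced by $1$, restricted to $\A^m=\{y_0=1\}$. On this chart $\cK_d$ is the pullback of $Q$ by the $d$-th power map.

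Kummer twists do not change Euler characteristics, and Galois \'etale covers of degree prime to $p$ multiply them by the degree \cite{Il}. Also, $\delta_{j+i}$ is the Euler characteristic of $P_{j+i}$ on the complement of two general hyperplanes in $\Lambda_{j+i}$. Hence, for a general affine subspace $\A^i\subset\A^m$,
\begin{equation}\label{Q}
\chi_c(\A^i,Q)=(-1)^{m-i}\delta_{j+i}.
\end{equation}
The coordinate subspaces count as general, since $(g,\lambda)$ is generic. Taking $i=0$ gives $\delta_0(\cK_d)=\delta_j>0$, so $\cK_d$ has full support. Decomposing $\PP^m$ into torus orbits, and using inclusion--exclusion on the open orbit, gives
\begin{equation}\label{chiK}
\chi(\PP^m,\cK_d)=d^m\sum_{i=0}^m\binom mi\delta_{j+i}+O(d^{m-1}).
\end{equation}

For $d=1$, the complex \eqref{Kd} is lisse on a dense open cone in $\A^{m+1}\setminus0$, and has monodromy $\mu$ along the rays. By genericity this cone meets every coordinate hyperplane. Thus $Q$ is tame at infinity on a general line, and $\cK_d$ is lisse at the generic points of the coordinate hyperplanes. By \eqref{Q} with $i=0,1$, the Artin conductors of $Q[1-m]$ at the finite points of a general line add up to $\delta_j+\delta_{j+1}$. The $d$-th power map is \'etale on the torus and multiplies degrees of divisors by $d$. Lemma \ref{conductor} therefore gives
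\[
\delta_1(\cK_d)=d(\delta_j+\delta_{j+1}).
\]

\emph{Step 4: conclusion.} By Lemmas \ref{fourier} and \ref{fibres},
\[
0\leq\delta_i(\cK_d)\leq d^i(\delta_j+\delta_{j+1})^i/\delta_j^{\,i-1}.
\]
Inverting the definition of polar degrees, we get
\[
\chi(\PP^m,\cK_d)=\sum_{i=0}^m(-1)^{m-i}(m-i+1)\delta_i(\cK_d)\leq d^m\frac{(\delta_j+\delta_{j+1})^m}{\delta_j^{\,m-1}}+O(d^{m-1}).
\]
Compare with \eqref{chiK} and let $d\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
All $\delta_j$ are nonnegative, and $\delta_0>0$. If $\delta_j>0$ and $j\leq n-2$, then Theorem \ref{B}(2) with $m=2$ reads
\[
\delta_j+2\delta_{j+1}+\delta_{j+2}\leq\delta_j+2\delta_{j+1}+\delta_{j+1}^2/\delta_j.
\]
So $\delta_j\delta_{j+2}\leq\delta_{j+1}^2$, and this is trivial when $\delta_j=0$. If $\delta_j>0$ and $\delta_{j+1}=0$, then the case $m=n-j$ shows that all later polar degrees vanish. Hence there are no internal zeros, and the successive ratios of the nonzero terms are at most $\delta_1/\delta_0$. This gives $\delta_j\leq\delta_1^{\,j}/\delta_0^{\,j-1}$, and Lemma \ref{betti} gives the bound for the Betti numbers.
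\end{proof}

\section{Applications and extensions}\label{appl}

\subsection{Singular varieties}

\begin{proof}[Proof of Corollary \ref{IH}]
The intersection complex $P$ of $X$ is simple. Its restriction $P_1$ is the intersection complex of an integral curve, that is, the shifted direct image of the constant sheaf on the normalization. So $\chi_0=d$ and $\chi_1=2g-2$, which gives $\delta_0=d$ and $\delta_1=2g-2+2d$.

Spread $X$ out over a finitely generated $\mathbb Z[1/\ell]$-algebra. By generic base change \cite[\S6.1]{BBD}, the intersection complex and the Euler characteristics of its general linear sections are compatible with specialization over a dense open set of the base. Over a closed point of this set the intersection complex is arithmetic. So Theorem \ref{A} applies to the polar degrees of $P$. We conclude by Lemma \ref{betti}, whose proof is valid over any algebraically closed field.
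\end{proof}

\begin{proof}[Proof of Corollary \ref{klt}]
By the effective base point free theorem \cite{Ko}, Kawamata--Viehweg vanishing and Castelnuovo--Mumford regularity, there is $k=k(n,s)$ such that $L=\pm kK_X$ is very ample. In the corresponding embedding,
\[
\delta_0=k^n|K_X^n|,\qquad\delta_1=(K_X+(n+1)L)\cdot L^{n-1}\leq(n+2)\delta_0.
\]
Corollary \ref{IH} gives the result with $c(n,s)=\binom{n+2}{2}(n+2)^nk^n$.
\end{proof}

\subsection{Complexity and exponential sums}

\begin{proof}[Proof of Corollary \ref{complexity}]
The complexity $c(P)$ is the largest total Betti number of the restriction of $P$ to a generic linear subspace. Since $\delta_i(P_j)=\delta_i(P)$ for $i\leq j$, Lemma \ref{betti} bounds it by $\sum_j(n-j+1)\delta_j$. By Theorem \ref{A}, each $\delta_j$ is at most $\max\{\delta_0,\delta_1^n/\delta_0^{\,n-1}\}$. This proves the first assertion. The second follows from Lemma \ref{fourier} and Theorem \ref{B}(1).
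\end{proof}

\begin{exmple}
Suppose that $\cF$, as in Theorem \ref{B}(1), is defined over $\mathbb F_q$ and is pure of weight zero. Let $t$ be the trace function of $\IC(\cF)$ on a general affine chart defined over $\mathbb F_q$. The Fourier transform preserves purity, so for all $\xi\in\mathbb F_q^n$ outside a proper closed subvariety,
\[
\Big|\sum_{x\in\mathbb F_q^n}t(x)\psi(\xi\cdot x)\Big|\leq\frac{a^n}{r^{n-1}}\,q^{n/2}.
\]
The constant is computed on a single general line, and for a given conductor it does not increase with the rank.
\end{exmple}

\end{document}
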